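# Constant-Factor Approximations for Wireless Link Scheduling in the SINR Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The link scheduling problem asks for a partition of $n$ wireless links into the fewest time slots such that every receiver meets its signal-to-interference-plus-noise (SINR) threshold. We give deterministic polynomial-time constant-factor approximations for both standard versions of the problem, uniform power and power control. We do the same for the maximum-weight feasible set. The results hold in every metric space and for every path-loss exponent. The best previous ratios were logarithmic, except for power control in fading metrics, where the ratio was $O(\log^*\Delta)$ with $\Delta$ the ratio of the longest to the shortest link.

## 1. Introduction

Avin et al. [1] study the geometry of SINR reception with interference cancellation. They name algorithms for capacity, scheduling and power control as a goal of that study. Even without cancellation, it has been open whether a schedule within a constant factor of the shortest can be found efficiently. We show that it can.

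### 1.1 The problems

An instance is a set $V$ of $n$ links in a metric space. Link $i$ has a sender $s_i$, a receiver $r_i$ and length $l_i=d(s_i,r_i)>0$. The path-loss exponent $\alpha>0$ and the threshold $\beta\ge1$ are constants, and the noise $N\ge0$ is arbitrary. A set $S\subseteq V$ is *feasible* with powers $P_i>0$ if

$$\frac{P_i}{l_i^\alpha}\ \ge\ \beta\Big(N+\sum_{j\in S\setminus\{i\}}\frac{P_j}{d(s_j,r_i)^\alpha}\Big)\qquad\text{for all } i\in S. \tag{1}$$

Under *uniform power*, all $P_i$ equal a given $P$, and each link is assumed to be feasible alone. Under *power control*, the algorithm chooses the powers. In each regime there are two problems, measured against the optimum for that regime.

- **Scheduling:** partition $V$ into the fewest feasible sets.
- **Weighted capacity:** given weights $\omega_i>0$, find a feasible set of maximum weight.

### 1.2 Previous work

Let $\Delta=\max_i l_i/\min_i l_i$. A metric is *fading* if there are constants $C_0$ and $m<\alpha$ such that, for $0<r\le R$, a ball of radius $R$ contains at most $C_0(R/r)^m$ points at mutual distance at least $r$. The plane with $\alpha>2$ is the main example.

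Scheduling with uniform power is NP-hard in the plane [7]. Unweighted capacity has constant-factor approximations for uniform power [6, 10] and for power control [16, 17]. These give $O(\log n)$-approximations for both of our problems. To our knowledge, the best previous ratios for the two problems are as follows.

| Regime | Metric | Previous ratio | This paper |
|---|---|---|---|
| Uniform power | plane, $\alpha>2$ | $O(\log n)$ [6] or $O(\log\Delta)$ [7] | $O(1)$ |
| Uniform power | arbitrary | $O(\log n)$ [10] | $O(1)$ |
| Power control | fading | $O(\log n)$ [16] or $O(\log^*\Delta)$ [12, 14] | $O(1)$ |
| Power control | arbitrary | $O(\log n)$ [17] | $O(1)$ |

Constant ratios were known for the fixed linear assignment $P_i\propto l_i^\alpha$ [11, 18]. A constant ratio for uniform-power scheduling was claimed in [15] and withdrawn in [6].

Halldórsson and Tonoyan [12] report that improving the scheduling ratio has been "frequently cited as perhaps the most fundamental open problem in the field". They also prove that conflict graphs defined by a rule on pairs of links cannot beat $\log^*\Delta$. Logarithmic lower bounds for first-fit appear in [13], but they do not compare uniform-power schedules with the uniform-power optimum.

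### 1.3 New results

**Theorem 1.** *With uniform power, scheduling and weighted capacity have deterministic polynomial-time $O(1)$-approximations in every metric space. The ratio depends only on $\alpha$.*

**Theorem 2.** *With power control, scheduling and weighted capacity have deterministic polynomial-time $O(1)$-approximations in every metric space. The ratio depends only on $\alpha$ and $\beta$.*

Both schedules are in fact within a constant factor of the *fractional* optimum. This is the least total weight on feasible sets that covers each link with weight at least one.

**Corollary 3.** *In fading metrics, both problems have $O(1)$-approximations when the powers may be chosen subject to a cap $P_{\max}$, provided each link is feasible alone.*

**Corollary 4.** *Suppose each receiver may cancel up to $b$ interfering signals. The algorithms of Theorems 1 and 2 are then $O(b+1)$-approximations.*

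### 1.4 Ideas

For uniform power, the scheduling algorithm greedily fills one slot after another. The usual analysis counts the remaining links and loses a factor $\log n$. We instead count the slots of an optimal schedule that are "loud" at a given link. We prove that this count, suitably smoothed, is $\Omega(t)$ at any link that survives $t$ rounds.

For power control, a linear program chooses the conflict graph. Its edges therefore depend on the whole instance, which avoids the lower bound of [12]. The key fact is that a link needs an edge to only one longer link in each optimal slot, namely the shortest one near it.

**Conventions.** Constants in $O(\cdot)$ depend only on the fixed parameters. For running times we take $\alpha$, the path losses $d(x,y)^\alpha$ and the other data to be rational. Rounding is harmless: by Lemma 5, changing the relative interference terms by a bounded factor changes both optima by a bounded factor.

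## 2. Tools

### 2.1 Splitting

The following form of signal strengthening [15] is due to Bang-Jensen and Halldórsson [2]. We give a Perron–Frobenius proof with a perturbation that makes it run in polynomial time.

**Lemma 5.** *Let $A(j,i)\ge0$ be weights on ordered pairs of distinct elements of a finite set, with $\sum_jA(j,i)\le D$ for all $i$, where $D>0$. For any $\eta>0$, the set can be partitioned in polynomial time into at most $\lceil6D/\eta\rceil$ classes such that every element receives total weight at most $\eta$ from its own class.*

*Proof.* Let the set have $p$ elements and put $q=\lceil6D/\eta\rceil$. If $q\ge p$, use singletons. Otherwise define a row-stochastic matrix by $M_{ij}=A(j,i)/(2D)+1/(2p)$ for $j\ne i$, with the remainder of each row on the diagonal. All entries are at least $1/(2p)$, so the stationary distribution satisfies $\pi_i\ge1/(2p)$.

Give the pair $\{i,j\}$ the cost $\pi_iM_{ij}+\pi_jM_{ji}$. The total cost is at most 1, and the pairs containing $i$ cost at most $2\pi_i$.

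Start with any $q$-colouring. While some $i$ has cost more than $3\pi_i/q$ to its own class, move it to a class where its cost is at most $2\pi_i/q$. Each move lowers the monochromatic cost by at least $1/(2p^2)$, so there are at most $2p^2$ moves. At the end, $\pi_i\sum_jA(j,i)/(2D)\le3\pi_i/q$, where $j$ ranges over the class of $i$. ∎

### 2.2 A smoothed kernel

Given numbers $\ell_i\ge l_i$, let $\prec$ order the links by nondecreasing $\ell_i$, breaking ties arbitrarily. Put

$$\rho(i,j)=\max\{\operatorname{diam}\{s_i,r_i,s_j,r_j\},\ \ell_i,\ \ell_j\},\qquad G(i,j)=\rho(i,j)^{-\alpha},\qquad \kappa=2^{\lceil\alpha\rceil}.$$

The function $\rho$ is symmetric, satisfies the triangle inequality, and has $\rho(i,i)=\ell_i$. Hence, for all links, not necessarily distinct,

$$\min\{G(h,j),\,G(j,i)\}\le\kappa\,G(h,i), \tag{2}$$

$$\min\{G(z,j)G(h,i),\ G(z,h)G(j,i)\}\le\kappa^2\,G(z,i)G(j,h). \tag{3}$$

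To prove (3), note that it is invariant under $z\leftrightarrow i$ and under $j\leftrightarrow h$. So we may assume that $G(z,j)$ is the largest of the four factors on the left. Then (2) gives $G(j,i)\le\kappa G(z,i)$ and $G(z,h)\le\kappa G(j,h)$. This is the Ptolemy inequality for quasi-metric kernels [4].

### 2.3 From a relaxation to both algorithms

A *relaxation* consists of a family of *basic* subsets of $V$ and, for each integer $k\ge1$, a finite system $Q_k$ of linear constraints. The system has polynomially many nonnegative variables, including one variable $y_j$ for each link. It may have exponentially many constraints, each of encoding length polynomial in the input size and $k$. We require three properties.

- **(A)** Singletons are basic, and every feasible set is a union of $O(1)$ basic sets.
- **(B)** If weights $\lambda_O\ge0$ on basic sets sum to at most $k$, then $Q_k$ has a solution with $y=\sum_O\lambda_O\mathbf 1_O$.
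- **(C)** Given a rational point, an algorithm returns either a violated constraint of $Q_k$, or $O(k)$ feasible sets covering each link $j$ at least $\lfloor y_j\rfloor$ times. Its running time is polynomial in $k$ and the sizes of the input and the point.

**Proposition 6.** *A relaxation yields $O(1)$-approximations for both problems. The schedule is within a constant factor of the fractional optimum.*

*Proof.* We use the round-or-cut method [3]. The ellipsoid method decides nonemptiness of a rational polyhedron in polynomial time, given a separation oracle and a polynomial bound on the size of each constraint [9, Theorem 6.4.1].

Run it on $Q_k$ together with some explicit side constraints. At each query, check the side constraints and then apply (C), stopping if (C) returns feasible sets. If every query is answered by a violated constraint, the method certifies that the system is infeasible. So when the system is feasible, we obtain $O(k)$ feasible sets from a point that satisfies the side constraints.

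For scheduling, impose $y_j\ge1$ for all $j$, and try $k=1,\dots,n$ in turn. By (A) and (B), we succeed by the time $k$ reaches a constant multiple of the fractional optimum. Subsets of feasible sets are feasible, so the cover gives a partition.

For weighted capacity, let $W^*$ be the largest weight of a basic set. By (A), $W^*$ is at least a constant fraction of the optimum, and $\omega_{\max}\le W^*\le n\omega_{\max}$. By trying the values $2^s\omega_{\max}$, we may assume we have $W$ with $W^*/2\le W\le W^*$.

Take $k=2n$ and impose $\sum_j\omega_jy_j\ge2nW$. This system is feasible by (B). We obtain $O(n)$ feasible sets of total weight at least $2nW-n\omega_{\max}\ge nW$. One of them has weight $\Omega(W)$. ∎

## 3. Uniform power

Define $\ell_i$ by $\ell_i^{-\alpha}=1/(\beta l_i^\alpha)-N/P$. If the right side is zero, link $i$ can only transmit alone. We set such links aside, giving each its own slot or considering it as a singleton solution. For the other links, $l_i\le\ell_i<\infty$, and (1) reads

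$$\sum_{j\in S\setminus\{i\}}\big(\ell_i/d(s_j,r_i)\big)^\alpha\le1. \tag{4}$$

Use the kernel of Section 2.2 with these $\ell_i$, and put

$$a(j,i)=G(j,i)/G(i,i)=(\ell_i/\rho(i,j))^\alpha .$$

Thus $0<a(j,i)\le1$ and $a(i,i)=1$. Write $a(S,i)=\sum_{j\in S}a(j,i)$ for a set $S$, and $a(\mu,i)=\sum_j\mu_ja(j,i)$ for a vector $\mu\ge0$.

Call $S$ *bounded* if $a(S,i)\le3$ for all $i\in S$. The bounded sets are our basic sets.

**Lemma 7.** *Every feasible set is bounded. Every bounded set can be split in polynomial time into $O(1)$ feasible sets.*

*Proof.* The first claim follows from (4) and $\rho(i,j)\ge d(s_j,r_i)$.

For the second, apply Lemma 5 to $a$ with $\eta=4^{-\alpha}$. Distinct links $i,j$ in one class satisfy $\ell_i,\ell_j\le\rho(i,j)/4$. So $\rho(i,j)$ is the diameter of their endpoints, and $d(s_j,r_i)\ge\rho(i,j)-l_i-l_j\ge\rho(i,j)/2$. The sum in (4) is therefore at most $2^\alpha4^{-\alpha}\le1$. ∎

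This gives property (A). We use the following constants:

$$\Gamma=6\kappa^2,\qquad \delta=\frac1{10\kappa^3},\qquad \Lambda=\frac{24\Gamma}{\delta},\qquad \tau=\frac{\delta^2}{60\Gamma^2},\qquad \varepsilon=\tau^2 .$$

Note that $\Lambda\varepsilon=\delta^3/(150\Gamma^3)<\delta/6$.

### 3.1 Domination

If $\mu$ interferes strongly with every link of a bounded set, then, up to a constant, it produces at least as much interference as that set everywhere. This is a discrete form of the weak domination principle of potential theory (see [8]).

**Lemma 8.** *Suppose $a(\mu,j)\ge\theta>0$ for all $j\in S$. Then, for every $i\in V$,*

$$a(S,i)^2\le\frac{2\kappa^2}{\theta}\,a(\mu,i)\sum_{j\in S}a(j,i)\,a(S,j). \tag{5}$$

*In particular, if $S$ is bounded, then*

$$a(S,i)\le\frac{\Gamma}{\theta}\,a(\mu,i). \tag{6}$$

*Proof.* Scale $\mu$ so that $\theta=1$. Write $m_j=a(j,i)$. For $j\in S$ put $p(z,j)=a(z,j)/a(\mu,j)$. Then $p(z,j)\le a(z,j)$ and $\sum_z\mu_zp(z,j)=1$. So $a(S,i)=\sum_z\mu_z\sum_{j\in S}m_jp(z,j)$, and Cauchy–Schwarz gives

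$$a(S,i)^2\le a(\mu,i)\sum_z\mu_z\sum_{j,h\in S}\frac{m_jm_h\,p(z,j)p(z,h)}{m_z}.$$

By (3), either $a(z,j)m_h\le\kappa^2m_z\,a(h,j)$, or the same holds with $j$ and $h$ exchanged. In both cases

$$\frac{m_jm_h\,p(z,j)p(z,h)}{m_z}\le\kappa^2\big(m_j\,a(h,j)\,p(z,h)+m_h\,a(j,h)\,p(z,j)\big).$$

Multiplying by $\mu_z$ and summing over $z,j,h$ gives (5). If $S$ is bounded, the sum in (5) is at most $3a(S,i)$, which gives (6). ∎

### 3.2 The greedy algorithm

Given $R\subseteq V$, the **two-sweep procedure** does the following.

1. Start with $A=\emptyset$. Scan $R$ in increasing order, adding $j$ to $A$ if $a(A,j)<1$.
2. Start with $S=\emptyset$. Scan $A$ in decreasing order, adding $j$ to $S$ if $a(S,j)<1$. Return $S$.

The first sweep is the greedy rule of [6], applied to our kernel.

**Lemma 9.** *The set $S$ is bounded, and $a(S,i)\ge\delta$ for every $i\in R$.*

*Proof.* A link of $S$ receives less than 1 from its $\prec$-predecessors in $S$, less than 1 from its successors, and 1 from itself. So $S$ is bounded. The second sweep also ensures that $a(S,j)\ge1$ for all $j\in A$.

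Fix $i\in R$ and write $m_j=a(j,i)$. By the first sweep, the links $j\preceq i$ of $A$ satisfy $\sum m_j\ge1$. Since each $m_j\le1$, some subset $B$ of them has $1\le a(B,i)\le2$.

Consider $j\prec h$ in $B$. By (2) there are two cases.

- $G(h,j)\le\kappa G(h,i)$. Then $a(h,j)\le\kappa m_h$, because $\ell_j\le\ell_i$.
- $m_j\le\kappa m_h$. Here we use $a(h,j)\le a(j,h)$, which holds because $\ell_j\le\ell_h$.

In either case $m_ja(h,j)\le\kappa m_h(m_j+a(j,h))$. For fixed $h$, the sum over $j\prec h$ is at most $3\kappa m_h$. For fixed $j$, the terms with $h\preceq j$ sum to at most $2m_j$. Therefore

$$\sum_{j\in B}m_j\,a(B,j)\le5\kappa\,a(B,i).$$

Apply (5) to $B$ with $\mu=\mathbf 1_S$ and $\theta=1$. It gives $1\le a(B,i)\le10\kappa^3a(S,i)$. ∎

**Peeling** takes integer demands $q_j\ge0$. In round $t=1,2,\dots$, let $R_t$ be the set of links with positive remaining demand. If $R_t$ is empty, stop. Otherwise compute $S_t\subseteq R_t$ by the two-sweep procedure, and lower the demand of each link of $S_t$ by one.

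### 3.3 The system $Q_k$

The variables are $y_j,u_i,x_{ij},v_{iz}\ge0$, for $i,j,z\in V$. Write $x_i=(x_{ij})_{j\in V}$ and

$$\Phi_i=u_i+a(x_i,i)/\Lambda .$$

For a set $Z$, let $W(Z)=\{j\in V:a(Z,j)\ge\delta/2\}$. The constraints are:

- **(U1)** $\Phi_i\le k$ and $x_{ii}=y_i$, for all $i$.
- **(U2)** $\Phi_z+v_{iz}/2\le u_i+a(x_i,z)/\Lambda$, for all $i,z$.
- **(U3)** For all $i$ and all bounded $Z$,
$$\sum_{j\in W(Z)}(y_j-x_{ij})\,a(j,i)\le\frac{4\Gamma}{\delta}\sum_{z\in Z}v_{iz}\,a(z,i).$$

To interpret the variables, fix a schedule and call a slot $O$ *loud at $i$* if $a(O,i)\ge\Lambda$. Then $u_i$ counts the slots that are loud at $i$. The variable $x_{ij}$ counts the other slots that contain $j$. The variable $v_{iz}$ counts the slots that are loud at $i$ but quiet at $z$.

**Lemma 10.** *Property (B) holds.*

*Proof.* All constraints except $\Phi_i\le k$ are homogeneous. So it suffices to treat one bounded set $O$ with $k=1$. Set

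$$y=\mathbf 1_O,\qquad u_i=\mathbf 1[a(O,i)\ge\Lambda],\qquad x_{ij}=(1-u_i)y_j,\qquad v_{iz}=u_i\,\mathbf 1[a(O,z)\le\Lambda/2].$$

Then $\Phi_i=\min\{1,a(O,i)/\Lambda\}$. If $i\in O$, then $u_i=0$ because $\Lambda>3$. This gives (U1).

If $u_i=0$, then (U2) says $\Phi_z\le a(O,z)/\Lambda$, which is true, and both sides of (U3) vanish.

Now let $u_i=1$. Constraint (U2) says $\Phi_z+v_{iz}/2\le1$. This holds because $\Phi_z\le1/2$ whenever $v_{iz}=1$.

For (U3), let $Z_0=\{z\in Z:a(O,z)\le\Lambda/2\}$. Apply (6) to $Z\setminus Z_0$ with $\mu=\mathbf 1_O$ and $\theta=\Lambda/2$. For each $j\in O$ it gives

$$a(Z\setminus Z_0,j)\le\frac{2\Gamma}{\Lambda}\,a(O,j)\le\frac{\delta}{4}.$$

Hence $a(Z_0,j)\ge\delta/4$ for all $j\in O\cap W(Z)$. A second application of (6) gives $a(O\cap W(Z),i)\le(4\Gamma/\delta)\,a(Z_0,i)$. This is (U3). ∎

### 3.4 Peeling takes $O(k)$ rounds

**Lemma 11.** *Take a solution of $Q_k$ and run peeling with demands $q_j\le y_j$. Then $\Phi_i\ge\varepsilon t$ whenever $i\in R_t$. In particular, there are at most $k/\varepsilon$ rounds.*

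*Proof.* Suppose not. Choose the least $t$ for which some $i\in R_t$ has $\Phi_i<\varepsilon t$. Put $g=t-u_i/\varepsilon$, so $g\le t$. Since $x_{ii}=y_i\ge1$,

$$1\le a(x_i,i)<\Lambda\varepsilon g. \tag{7}$$

Hence $g>6$. Put $h=\lfloor g/2\rfloor$. Then $g/3\le h\le g/2$ and $1\le t-h<t$.

Each of the sets $S_{t-h},\dots,S_{t-1}$ contributes at least $\delta$ at $i$, by Lemma 9. Their total contribution is therefore at least $g\delta/3$. We show that it is smaller than this.

*Step 1: the first of these rounds.* Let $Z=S_{t-h}$. By minimality of $t$, each $z\in Z$ has $\Phi_z\ge\varepsilon(t-h)\ge u_i+\varepsilon g/2$. So (U2) gives

$$a(x_i,z)\ge\frac{\Lambda}{2}\,(\varepsilon g+v_{iz})\qquad\text{for all } z\in Z.$$

Let $Z'=\{z\in Z:v_{iz}>\tau g\}$. Apply (6) with $\mu=x_i$, first to $Z$ with $\theta=\Lambda\varepsilon g/2$, and then to $Z'$ with $\theta=\Lambda\tau g/2$. Together with (7), this gives

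$$a(Z,i)\le2\Gamma,\qquad a(Z',i)\le2\Gamma\tau. \tag{8}$$

Put $W=W(Z\setminus Z')$.

*Step 2: links outside $W$.* Let $t-h\le t'<t$. Every $j\in S_{t'}$ lies in $R_{t-h}$, so $a(Z,j)\ge\delta$ by Lemma 9. If $j\notin W$, it follows that $a(Z',j)\ge\delta/2$. By (6) and (8),

$$a(S_{t'}\setminus W,i)\le\frac{2\Gamma}{\delta}\,a(Z',i)\le\frac{4\Gamma^2\tau}{\delta}.$$

Over the $h$ rounds, the links outside $W$ contribute at most $2\Gamma^2\tau g/\delta$.

*Step 3: links in $W$.* Each link $j$ is used in at most $y_j$ rounds. By (U3) for $i$ and $Z\setminus Z'$, and by (7) and (8), the links in $W$ contribute at most

$$\sum_{j\in W}y_j\,a(j,i)\le a(x_i,i)+\frac{4\Gamma}{\delta}\,\tau g\,a(Z,i)\le\Lambda\varepsilon g+\frac{8\Gamma^2\tau g}{\delta}.$$

The total is at most $g(\Lambda\varepsilon+10\Gamma^2\tau/\delta)=g(\Lambda\varepsilon+\delta/6)<g\delta/3$. This is a contradiction.

The bound on the number of rounds follows from $\Phi_i\le k$. ∎

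**Proof of Theorem 1.** It remains to verify (C). Given a point, check nonnegativity, (U1) and (U2) directly. Then run peeling with demands $\lfloor y_j\rfloor$, stopping at the first round $t$ in which some $i\in R_t$ has $\Phi_i<\varepsilon t$.

Suppose this happens. The proof of Lemma 11 used only one instance of (U3), the one for $i$ and $Z\setminus Z'$. That instance must be violated, and we can compute it.

Otherwise peeling ends within $k/\varepsilon$ rounds, and Lemma 7 turns its output into $O(k)$ feasible sets. Proposition 6 now applies. ∎

For scheduling, no linear program has to be solved. By Lemmas 10 and 11, peeling with unit demands ends within $\mathrm{OPT}/\varepsilon$ rounds.

## 4. Power control

In this section take $\ell_i=l_i$, and put $\sigma_i=l_i^\alpha$, so that $\sigma_iG(i,i)=1$. For a set $E$, let $\sigma_E$ be the vector $\sigma$ restricted to $E$, and let $\sigma(E)$ be the sum of its entries. For nonnegative vectors write

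$$(G\mu)_i=\sum_jG(i,j)\mu_j,\qquad\langle\mu,\nu\rangle=\sum_{i,j}\mu_i\nu_jG(i,j).$$

Let $d(i,j)$ be the least distance between an endpoint of $i$ and an endpoint of $j$. Then $d(i,p)\le d(i,j)+l_j+d(j,p)$. Put

$$w(j,i)=\sigma_j/d(i,j)^\alpha ,$$

which is infinite if $d(i,j)=0$.

Say that $j$ is *near* $i$, written $j\trianglelefteq i$, if $j\preceq i$ and $d(i,j)\le l_i$. Write $j\triangleleft i$ if in addition $j\ne i$.

### 4.1 Feasibility in an arbitrary metric

A set $O$ is *good* if it satisfies the following three conditions. The good sets are our basic sets.

- **(a)** $d(i,j)>4l_j$ for all $j\prec i$ in $O$.
- **(b)** For each $i\in O$, the sum of $w(j,i)$ over those $j\in O$ with $j\prec i$ and $d(i,j)\le3l_i$ is at most 1.
- **(c)** $\langle\sigma_E,\sigma_E\rangle\le2\sigma(E)$ for all $E\subseteq O$.

Conditions like (a) and (b) appear in [12, 17]. Condition (c) takes the place of the packing arguments that need a fading metric.

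**Lemma 12.** *A feasible set, given with its powers, can be split in polynomial time into $O(1)$ good sets.*

*Proof.* Let $A(j,i)=P_j\sigma_i/(P_i\,d(s_j,r_i)^\alpha)$. Feasibility gives $\sum_{j\ne i}A(j,i)\le1$. By Lemma 5 we may assume that these sums are at most a constant $\eta<30^{-\alpha}$.

For (c), put $X_i=P_i/\sigma_i$. Then $\sigma_iA(j,i)\ge\sigma_i\sigma_jG(i,j)X_j/X_i$. Sum this over ordered pairs of distinct links in $E$, and use $X_j/X_i+X_i/X_j\ge2$. It follows that the off-diagonal part of $\langle\sigma_E,\sigma_E\rangle$ is at most $\sigma(E)$. The diagonal part equals $\sigma(E)$.

For (a) and (b), note that for each $i$,

$$\sum_{j\ne i}\Big(\frac{l_il_j}{d(s_j,r_i)\,d(s_i,r_j)}\Big)^\alpha=\sum_{j\ne i}A(j,i)A(i,j)\le\eta. \tag{9}$$

Let $j\prec i$ and $D=d(i,j)$. Both endpoints of $j$ are within $D+l_j$ of one endpoint of $i$. Hence

$$d(s_j,r_i)\,d(s_i,r_j)\le(D+l_j)(D+2l_i).$$

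If $D\le4l_j$, this is at most $30l_il_j$, which contradicts (9). This proves (a). If $4l_j<D\le3l_i$, it is at most $7Dl_i$. So the sum in (b) is at most $7^\alpha\eta\le1$. ∎

Singletons are good, so property (A) holds.

The next lemma is Kesselheim's power assignment [16, 17]. We need it for an arbitrary order rather than the order by length, so we include a proof. Put $c=1/(8\beta(\beta+1)3^\alpha)$.

**Lemma 13.** *Suppose $T$ has a linear order $\sqsubset$ such that $\sum_{h\sqsubset i}w(h,i)\le c$ for all $i\in T$. Take any positive $N'\ge N$. Working from the last link to the first, define*

$$X_j=N'+\sum_{i\sqsupset j}\frac{P_i}{d(s_i,r_j)^\alpha},\qquad P_j=2\beta\sigma_jX_j .$$

*Then $T$ is feasible with these powers.*

*Proof.* Fix $j$. Put $D_i=d(s_i,r_j)>0$ and $Y=\sum_{h\sqsubset j}P_h/D_h^\alpha$. The signal at $r_j$ is $2\beta X_j$, and the interference plus noise is at most $X_j+Y$. So it suffices to show that $Y\le X_j$.

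Expanding each $P_h$ gives

$$Y\le2\beta cN'+2\beta\sum_{i\in T}P_i\sum_{h\sqsubset i,\ h\sqsubset j}\frac{\sigma_h}{d(s_i,r_h)^\alpha D_h^\alpha}.$$

For $h\sqsubset j$ we have $l_h\le D_h$, because $w(h,j)\le1$. Hence

$$D_i\le d(s_i,r_h)+l_h+D_h\le3\max\{d(s_i,r_h),D_h\}.$$

Each term of the inner sum is therefore at most $(3/D_i)^\alpha(w(h,i)+w(h,j))$, and the inner sum is at most $2c(3/D_i)^\alpha$.

Put $\theta=4\beta3^\alpha c=1/(2\beta+2)$. Then

$$Y\le\theta\Big(N'+\sum_{i\in T}P_i/D_i^\alpha\Big)=\theta\big(Y+(2\beta+1)X_j\big).$$

This rearranges to $Y\le X_j$. ∎

**Lemma 14.** *Suppose $T$ satisfies (c), and $\sum_{j\in T,\,j\triangleleft i}w(j,i)=O(1)$ for all $i\in T$. Then $T$ can be split in polynomial time into $O(1)$ feasible sets.*

*Proof.* By Lemma 5 we may assume that these sums are at most $1/2$.

Let $E\subseteq T$ be nonempty, and let $E^*$ consist of the links of $E$ that are near no other link of $E$. If $j\triangleleft i$, then $\sigma_j\le\sigma_iw(j,i)$. Summing over such pairs in $E$ gives $\sigma(E\setminus E^*)\le\sigma(E)/2$. By (c),

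$$\sum_{i\in E^*}\sigma_i(G\sigma_E)_i\le2\sigma(E)\le4\sigma(E^*).$$

So some $i\in E^*$ has $(G\sigma_E)_i\le4$.

Suppose $h\in E$ is not near $i$. Since $i$ is not near $h$ either, $d(h,i)>\max\{l_h,l_i\}$. Hence $\rho(h,i)\le3d(h,i)$, and $w(h,i)\le3^\alpha\sigma_hG(h,i)$. It follows that

$$\sum_{h\in E\setminus\{i\}}w(h,i)\le\tfrac12+4\cdot3^\alpha .$$

Starting with $E=T$, repeatedly remove such a link and place it last among the links that remain. This produces an order $\sqsubset$ with $\sum_{h\sqsubset i}w(h,i)=O(1)$ for all $i$. Lemma 5 splits $T$ into $O(1)$ sets in which these sums are at most $c$. Lemma 13 applies to each of them. ∎

The kernel $G$ need not be positive semidefinite. The following substitute for Cauchy–Schwarz lets us control a union of many good sets.

**Lemma 15.** *For all $\mu,\nu\ge0$, we have $2\langle\mu,\nu\rangle\le\kappa\big(\langle\mu,\mu\rangle+\langle\nu,\nu\rangle\big)$.*

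*Proof.* Let $B(i,t)=\{j:\rho(i,j)\le t\}$. Suppose $\mu_i\nu_j>0$ and $\rho(i,j)\le t$. Then $\nu(B(i,t))$ and $\mu(B(j,t))$ are positive. Also $B(j,t)\subseteq B(i,2t)$ and $B(i,t)\subseteq B(j,2t)$. So the inequality $x+1/x\ge2$ gives

$$2\le\frac{\mu(B(i,2t))}{\nu(B(i,t))}+\frac{\nu(B(j,2t))}{\mu(B(j,t))}.$$

Multiply by $\mu_i\nu_j$ and sum over all such pairs:

$$2\sum_{\rho(i,j)\le t}\mu_i\nu_j\le\sum_{\rho(i,j)\le2t}(\mu_i\mu_j+\nu_i\nu_j).$$

Now integrate against $\alpha t^{-\alpha-1}\,dt$ over $t>0$, and use $2^\alpha\le\kappa$. ∎

### 4.2 The system $Q_k$

For each link $i$, let

$$F_i=\{p:\ p\prec i,\ \ 4l_p<d(i,p)\le3l_i\}.$$

The nonnegative variables are $y_i$ for each link, $x_{ij}$ for $j\trianglelefteq i$, and $z_{ip}$ for $p\in F_i$. The constraints are:

- **(P1)** $\sum_{i:\,j\trianglelefteq i}x_{ij}\le k$, for all $j$.
- **(P2)** $x_{ij}+\sum_{p\in F_i:\,j\trianglelefteq p}z_{ip}\ge y_i$, for all $j\trianglelefteq i$.
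- **(P3)** $\sum_{p\in F_i}z_{ip}\,w(p,i)\le y_i$, for all $i$.
- **(P4)** For every vector $\nu$ with $\nu_j/\sigma_j\in\{0,1,\dots,k\}$ for all $j$,
$$\sum_jy_j\sigma_j\max\{0,\ (G\nu)_j-\kappa^2k\}\le\tfrac12\langle\nu,\nu\rangle .$$

Constraint (P2) gives link $i$ two ways to deal with a link $j$ near it. It can declare a conflict with $j$, using $x_{ij}$. Or it can pay, using $z_{ip}$, to tolerate all links near some $p$ at once.

**Lemma 16.** *Property (B) holds.*

*Proof.* For a good set $O$, define the following point, with all other variables zero.

- Put $y=\mathbf 1_O$.
- Put $x_{ij}=1$ if $i$ is the $\prec$-first link of $O$ with $j\trianglelefteq i$.
- Put $z_{ip}=1$ if $i,p\in O$ and $p\in F_i$.

We show that (P2) and (P3) hold, and that (P1) and (P4) hold with their right sides divided by $k$. Taking the combination with weights $\lambda_O$ then proves the lemma.

The left side of (P1) is at most 1, and (P3) follows from (b).

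For (P2), let $i\in O$ and $j\trianglelefteq i$. Let $p$ be the first link of $O$ with $j\trianglelefteq p$. If $p=i$, then $x_{ij}=1$. Otherwise $p\prec i$ and $d(i,p)\le l_i+l_j+l_p\le3l_i$. By (a), $p\in F_i$, and so $z_{ip}=1$.

For (P4), let $E=\{j\in O:(G\nu)_j>\kappa^2k\}$. The left side equals $\langle\nu,\sigma_E\rangle-\kappa^2k\,\sigma(E)$. Apply Lemma 15 to $\nu/(\kappa k)$ and $\sigma_E$, and use (c). This gives

$$\langle\nu,\sigma_E\rangle\le\frac{\langle\nu,\nu\rangle}{2k}+\kappa^2k\,\sigma(E),$$

as required. ∎

### 4.3 Rounding

**Lemma 17.** *Property (C) holds.*

*Proof.* Check nonnegativity and (P1)–(P3) directly. Taking $j=i$ in (P2) gives $x_{ii}\ge y_i$, so $y_i\le k$ by (P1). Replace each link $j$ by $\lfloor y_j\rfloor$ copies. We place two kinds of directed weights on pairs of distinct copies.

*Step 1: conflict weights.* If $j\trianglelefteq i$ and $x_{ij}\ge y_i/2$, place weight 1 from each copy of $i$ to each copy of $j$. In particular, distinct copies of one link conflict. By (P1), a copy of $j$ receives total conflict weight at most $2\sum_ix_{ij}\le2k$.

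*Step 2: kernel weights.* Given a nonempty set $E$ of copies, let $\nu_j$ be $\sigma_j$ times the number of copies of $j$ in $E$. Suppose that $(G\nu)_j>2\kappa^2k$ whenever $\nu_j>0$. Since $y_j\sigma_j\ge\nu_j$, the left side of (P4) then exceeds $\frac12\langle\nu,\nu\rangle$. In that case we return this violated constraint.

Otherwise $E$ contains a copy of some $j$ with $(G\nu)_j\le2\kappa^2k$. Starting with all the copies, repeatedly remove such a copy and place it last among those that remain. If no violated constraint is found, this orders all the copies. Place weight $\sigma_hG(h,j)$ from each copy of $h$ to each later copy of $j$. Each copy receives total kernel weight at most $2\kappa^2k$.

*Step 3: splitting.* Apply Lemma 5 to the sum of the two weights, with $\eta=1/2$. This gives $O(k)$ classes. We show that each class $T$ satisfies the hypotheses of Lemma 14.

The class $T$ contains no conflict, so it is a set of distinct links. Each member receives kernel weight at most $1/2$ from $T$. So for every $E\subseteq T$,

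$$\langle\sigma_E,\sigma_E\rangle\le\sigma(E)+2\cdot\tfrac12\,\sigma(E).$$

Thus $T$ satisfies (c).

Next, take any $p\in V$ and let $E=\{j\in T:j\trianglelefteq p\}$. Any two endpoints of links in $E$ are within $5l_p$ of each other. So (c) gives $\sigma(E)^2(5l_p)^{-\alpha}\le2\sigma(E)$, and hence

$$\sum_{j\in T,\ j\trianglelefteq p}\sigma_j\le2\cdot5^\alpha\sigma_p. \tag{10}$$

Finally, let $i,j\in T$ with $j\triangleleft i$. They do not conflict, so $x_{ij}<y_i/2$. By (P2),

$$\sum_{p\in F_i:\,j\trianglelefteq p}z_{ip}\ge y_i/2 .$$

Each $p$ in this sum satisfies $d(i,j)\ge d(i,p)-2l_p\ge d(i,p)/2$. Using (10) and then (P3), we obtain

$$\sum_{j\in T,\ j\triangleleft i}w(j,i)\le\frac2{y_i}\sum_{p\in F_i}z_{ip}\,\frac{2^\alpha}{d(i,p)^\alpha}\sum_{j\in T,\ j\trianglelefteq p}\sigma_j\le\frac{4\cdot10^\alpha}{y_i}\sum_{p\in F_i}z_{ip}\,w(p,i)\le4\cdot10^\alpha .$$

Lemma 14 now splits each class into $O(1)$ feasible sets, and Lemma 13 supplies their powers. ∎

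**Proof of Theorem 2.** Lemmas 12, 16 and 17 give properties (A), (B) and (C). Apply Proposition 6. ∎

## 5. Limited power and interference cancellation

**Proof of Corollary 3.** Following Wan et al., as described in [17], call a link *weak* if $4\beta Nl_i^\alpha>P_{\max}$, and *strong* otherwise. It suffices to approximate the two classes separately.

*Weak links.* In a feasible set of weak links, every power lies in $(P_{\max}/4,P_{\max}]$. So the sums in (4), computed for $P=P_{\max}$, are at most 4. (A link with $\ell_i=\infty$ must transmit alone in either regime.) By Lemma 5, the set is a union of $O(1)$ sets that are feasible at uniform power $P_{\max}$. Theorem 1 therefore handles the weak links.

*Strong links.* Apply Theorem 2 without the cap, and use Lemma 12 to split each resulting set into good sets. It remains to split a good set $O$ of strong links into $O(1)$ sets that are feasible under the cap. We claim that for each $i\in O$,

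$$\sum_{j\in O\setminus\{i\}}\Big(\frac{\min\{l_i,l_j\}}{d(i,j)}\Big)^\alpha=O(1). \tag{11}$$

By (a), the links $j\ne i$ with $d(i,j)\le l_i$ precede $i$. By (b), they contribute at most 1. Group the other links according to the integers $s,t\ge0$ for which

$$2^sl_i<d(i,j)\le2^{s+1}l_i,\qquad2^{-t-1}l_i<\min\{l_i,l_j\}\le2^{-t}l_i .$$

Each link in a group has an endpoint within $2^{s+1}l_i$ of $s_i$ or $r_i$. By (a), these endpoints are more than $2^{-t-1}l_i$ apart. So the group has $O(2^{(s+t)m})$ links, each contributing at most $2^{-(s+t)\alpha}$. Since $m<\alpha$, (11) follows.

By Lemma 5, split $O$ into $O(1)$ sets in which the sums in (11) are at most $c$. Apply Lemma 13 to each of them, with the order $\prec$ and $N'=P_{\max}/(4\beta\max_{j\in O}\sigma_j)\ge N$. By induction from the longest link down,

$$P_j\le\frac{P_{\max}}2+2\beta P_{\max}\sum_{i\succ j}w(j,i)\le\frac{P_{\max}}2+2\beta cP_{\max}\le P_{\max}.$$

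So the powers respect the cap. ∎

**Proof of Corollary 4.** Suppose a set of links succeeds with at most $b$ cancellations per receiver. Then (1) holds for each link after at most $b$ terms are deleted from its sum. Join each link to the links whose terms it deletes.

Every subgraph of this graph has average degree at most $2b$, so the graph is $(2b+1)$-colourable. Each colour class satisfies (1) with the same powers and no cancellation. Thus cancellation improves either optimum by a factor of at most $2b+1$. ∎

## 6. What remains open

Our constants are exponential in $\alpha$ and very large; we have not tried to optimize them. The theorems do not cover other fixed power assignments, such as the square-root assignment of [5]. They also do not give a constant ratio when receivers may cancel arbitrarily many signals. The exponential chain in [1] shows that an algorithm for that case would have to use cancellation itself.

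## References

1. C. Avin, A. Cohen, Y. Haddad, E. Kantor, Z. Lotker, M. Parter, D. Peleg. SINR diagram with interference cancellation. SODA 2012; arXiv:1309.3193.
2. J. Bang-Jensen, M. M. Halldórsson. Vertex coloring edge-weighted digraphs. *Information Processing Letters*, 2015.
3. R. Carr, L. Fleischer, V. Leung, C. Phillips. Strengthening integrality gaps for capacitated network design and covering problems. SODA 2000.
4. M. Frazier, F. Nazarov, I. Verbitsky. Global estimates for kernels of Neumann series and Green's functions. arXiv:1403.3945.
5. A. Fanghänel, T. Kesselheim, H. Räcke, B. Vöcking. Oblivious interference scheduling. PODC 2009.
6. O. Goussevskaia, M. M. Halldórsson, R. Wattenhofer. Algorithms for wireless capacity. *IEEE/ACM Transactions on Networking*, 2014; arXiv:1203.0536. Preliminary version with E. Welzl, INFOCOM 2009.
7. O. Goussevskaia, Y. A. Oswald, R. Wattenhofer. Complexity in geometric SINR. MobiHoc 2007.
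8. A. Grigor'yan, I. Verbitsky. Pointwise estimates of solutions to nonlinear equations for nonlocal operators. arXiv:1707.09596.
9. M. Grötschel, L. Lovász, A. Schrijver. *Geometric Algorithms and Combinatorial Optimization*. Springer, 1988.
10. M. M. Halldórsson, P. Mitra. Wireless capacity with oblivious power in general metrics. SODA 2011; arXiv:1010.4249.
11. M. M. Halldórsson, P. Mitra. Wireless capacity and admission control in cognitive radio. INFOCOM 2012.
12. M. M. Halldórsson, T. Tonoyan. How well can graphs represent wireless interference? STOC 2015; arXiv:1411.1263.
13. M. M. Halldórsson, T. Tonoyan. The price of local power control in wireless scheduling. arXiv:1502.05279.
14. M. M. Halldórsson, T. Tonoyan. Effective wireless scheduling via hypergraph sketches. arXiv:1806.10964.
15. M. M. Halldórsson, R. Wattenhofer. Wireless communication is in APX. ICALP 2009.
16. T. Kesselheim. A constant-factor approximation for wireless capacity maximization with power control in the SINR model. SODA 2011.
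17. T. Kesselheim. Approximation algorithms for wireless link scheduling with flexible data rates. ESA 2012; arXiv:1205.1331.
18. T. Tonoyan. On the problem of wireless scheduling with linear power levels. arXiv:1107.4981.
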